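\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Property}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\lda}{\lambda}
\newcommand{\prt}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\TT}{\mathbb T}
\newcommand{\cf}{\mathcal F}
\newcommand{\cn}{\mathcal N}
\newcommand{\hn}{\hat n}
\newcommand{\hf}{\hat f}
\newcommand{\cR}{\check R}
\newcommand{\fs}{\mathfrak s}

\title{Generalized hydrodynamics of the non-linear super-Schr\"odinger equation from its super-Yangian symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
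We prove that the repulsive quantum non-linear Schr\"odinger equation with $M$ bosonic and $N$ fermionic components obeys, on the Euler scale, the generalized hydrodynamics predicted by the nested Bethe ansatz. The result holds for all $M$ and $N$, all positive couplings and all macroscopic times. It applies to every initial state whose size, particle number and energy are at most of the order of the macroscopic length. The Yang--Gaudin gas and the Bose--Fermi mixtures are included. Neither local equilibrium nor the string hypothesis is assumed. The strings are detected by operators built from the super-Yangian $Y(gl(M|N))$, and their hydrodynamic equations express the conservation of these operators.
\end{abstract}

\section{Introduction}

The quantum non-linear Schr\"odinger equation with several components describes a one-dimensional gas with contact interaction and internal degrees of freedom. It is the model for which the nested Bethe ansatz was invented \cite{Yang,Gau,Suth,LY}, and on the line it has a Yangian symmetry \cite{MW,MRSZ}. Caudrelier and Ragoucy \cite{CR} treated $M$ bosons and $N$ fermions together, under the name of non-linear super-Schr\"odinger (NLSS) equation. They solved it with a graded Zamolodchikov--Faddeev (ZF) algebra and constructed its $Y(gl(M|N))$ symmetry. The solution is exact for any number of particles, but it does not say how a gas of positive density moves.

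Generalized hydrodynamics (GHD) \cite{CDY,BCDF} proposes an answer. The gas should be described at large scales by local densities of rapidities and of Bethe strings, each transported with a velocity that depends on all of them. For multicomponent gases these equations were studied in \cite{MBPC,Wang,SCP}. Their derivation assumes local relaxation and the string hypothesis \cite{Tak}.

Rigorous results are known for classical systems such as hard rods \cite{BDS}, the box-ball system \cite{CS} and the Toda lattice \cite{Agg}. In the quantum case, an exact transport equation was found recently for the rational Calogero model \cite{BE}. For the one-component gas, Doyon and H\"ubner proposed several routes to a microscopic derivation \cite{DH} and proved that the GHD equation is well posed \cite{HD}. We know of no derivation for a model with non-diagonal scattering. In such a model each collision entangles the internal states, and there are in general infinitely many species of strings.

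In this article we derive the nested GHD equations from the unitary evolution of the NLSS model. The equations and the theorem are stated in section \ref{sec2}. We then extract from the RTT relations an operator $A(\lda)$ for each species of strings (section \ref{sec3}). It is the off-diagonal block of a reducible product of two monodromy matrices, so it is conserved. The monodromy matrices move particles in one direction only, and this allows us to split $A(\lda)$ exactly into a part on the left of a given point and a part on its right (section \ref{sec4}). It follows that a string located at $x$ makes $A(\lda)$ oscillate in $\lda$, with a frequency given by the density of states integrated up to $x$. The conservation of these frequencies is GHD (section \ref{sec5}).

Several ingredients come from earlier work. We write GHD in the integrated form of \cite{DSY,HD}. Our charges are analogues of the quasi-local charges of \cite{IMP}, and the string densities are defined from them by string--charge duality \cite{IQDB,FP}. The half-line locality of ZF operators is familiar from \cite{Sch,Lech}, and the splitting of $A(\lda)$ is close in spirit to the factorization of semicausal operations \cite{ESW}. The frequency distributions are Wigner measures \cite{LP}.

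\section{The NLSS equation and its hydrodynamics\label{sec2}}

\subsection{Fock space}

Let $V=\CC^{M|N}$ with $M+N\ge1$, and let $P$ be the graded flip of $V\otimes V$. An $n$-particle state is a function $\RR^n\to V^{\otimes n}$ invariant under the simultaneous graded exchange of positions and internal indices. The Hamiltonian is
$$H=-\sum_j\prt_{x_j}^2+2g\sum_{i<j}\delta(x_i-x_j),\qquad g>0 .$$
We choose the unit of length so that $g=1$. States are identified with their restrictions to $C_n=\{x_1<\dots<x_n\}$, so the Fock space is $\cf=\bigoplus_nL^2(C_n;V^{\otimes n})$. All tensor products below are ordinary ones: the grading enters only through the flips.

We write $\hn$ for the number operator, and $\hn_I$, $\hn_{<x}$, $\hn_{>x}$ for the numbers of particles in an interval or a half-line. The states with all particles in $I$ form a subspace $\cf(I)$. Concatenation of wave functions gives
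\begin{equation}\label{fact}
\cf=\cf(-\infty,x)\otimes\cf(x,\infty).
\end{equation}

We use the standard diagonalization of $H$, namely the Fock representation of the ZF algebra (see \cite{Yang,Gut} and section 2.3 of \cite{CR}). The formula
$$(\pi(s_j)F)(k)=S_{j,j+1}(k_{j+1}-k_j)F(s_jk),\qquad S(u)=\frac{uP-i}{u+i},$$
defines a unitary representation of the symmetric group on $L^2(\RR^n;V^{\otimes n})$. Give its invariant vectors the squared norm $\|F\|_{L^2}^2/n!$, and let $\check F$ be the inverse Fourier transform of $F$. Then $F\mapsto\check F|_{C_n}$ is unitary onto $L^2(C_n;V^{\otimes n})$, and it turns multiplication by $\sum_jk_j^2$ into $H$. Thus every matrix function of the rapidities $k_j$ that commutes with $\pi$ is a conserved operator on $\cf$.

\subsection{Monodromy matrices and local densities}

The auxiliary spaces are labelled by the fat hook and its interior,
\begin{align*}
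\HH&=\{(a,s)\in\mathbb Z_{\ge0}^2\setminus\{(0,0)\}:\ a\le M\text{ or }s\le N\},\\
\II&=\{(a,s):\ a,s\ge1,\ (a+1,s)\in\HH,\ (a,s+1)\in\HH\}.
\end{align*}
The other nodes of $\HH$ with $a,s\ge1$ are called border nodes. For $(a,s)\in\HH$, let $W=W_{a,s}\subset V^{\otimes as}$ be the irreducible $gl(M|N)$-module whose Young diagram has $a$ rows of length $s$. It is $\CC$ if $as=0$. On $W\otimes V$, let $\Omega$ be the sum of the graded transpositions of $V$ with the $as$ factors of $W$. Then $\Pi=(\Omega+a)/(a+s)$ is an orthogonal projection. With $\sigma:W\otimes V\to V\otimes W$ the graded flip, we set
\begin{equation}\label{R}
R_{a,s}(u)=\sigma\Big(1-\Pi+\frac{u-i\kappa}{u+i\kappa}\,\Pi\Big),\qquad\kappa=\frac{a+s}2 .
\end{equation}
In particular $R_{1,1}=S$. The monodromy matrix carries $W$ through the gas from left to right:
$$T_{a,s}(\lda)=R_{a,s}(\lda-k_n)\cdots R_{a,s}(\lda-k_1):\quad W\otimes\cf\to\cf\otimes W .$$
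It is conserved, and unitary for real $\lda$. Up to conventions, $T_{1,1}$ is the well-bred operator that generates $Y(gl(M|N))$ in \cite{CR}. We omit the indices $a,s$ when no confusion can arise.

The number of particles that $T(\lda)$ pushes across the point $x$ is $2\pi q(\lda,x)$, where
\begin{equation}\label{q}
q(\lda,x)=\frac1{2\pi}\big(T(\lda)^{-1}\hn_{>x}T(\lda)-\hn_{>x}\big).
\end{equation}
We will see that $q$ is a non-negative density for the conserved charge $(2\pi i)^{-1}T^{-1}\prt_\lda T$. Let $L$ be the macroscopic length and $\tau$ the normalized ordinary trace over $W$.

\begin{defi}
The height observables are, for $\lda\in\RR$ and $x\in(-\infty,\infty]$,
$$\hat m(x)=\frac{\hn_{<Lx}}L,\qquad\hat h_{a,s}(\lda,x)=\frac1L\int_{-\infty}^{Lx}\tau\,q_{a,s}(\lda,x')\,dx' .$$
For any of them, $\hf$, we write $\hf_t=e^{iLtH}\hf e^{-iLtH}$.
\end{defi}

\subsection{The hydrodynamic equations}

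Let $*$ denote convolution in $\lda$, and put
$$K_j(\lda)=\frac1{2\pi}\,\frac j{\lda^2+j^2/4},\qquad\fs(\lda)=\frac1{2\cosh\pi\lda}.$$
For any family $h$ indexed by $\HH$ we write
$$h^r_{a,s}=h_{a,s-1}+h_{a,s+1},\qquad h^c_{a,s}=h_{a-1,s}+h_{a+1,s}$$
whenever the nodes involved are in $\HH$. At a border node exactly one of the two is defined. The species of quasi-particles are labelled by $\alpha\in\{0\}\cup\II$, where $0$ stands for the rapidities $k_j$ and $\II$ for the strings.

\begin{defi}\label{profile}
A profile $p$ is a family of continuous functions $m(x)$ and $h_{a,s}(\lda,x)$, with $\lda\in\RR$ and $x\in[-\infty,\infty]$, for which there exist functions $\Phi_\alpha(\lda,x)$ with the following properties.
\begin{itemize}
\item[(i)] $m=\int\Phi_0\,d\lda$, \ $h_{0,s}=0$, \ $h_{a,0}=K_a*\Phi_0$ \ and \ $0\le h_{a,s}\le K_{a+s}*\Phi_0$.
\item[(ii)] $h_\alpha=\fs*(h^r_\alpha-\Phi_\alpha)$ for $\alpha\in\II$. At a border node, $h=\fs*h^r$ or $h=\fs*h^c$, whichever is defined.
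\item[(iii)] Put $Y_0=x/2\pi+h_{1,1}$, and $Y_\alpha=h^r_\alpha-h^c_\alpha$ for $\alpha\in\II$. For almost every $\lda$, $\Phi_\alpha$ vanishes at $x=-\infty$, and both $\Phi_\alpha$ and $Y_\alpha-\Phi_\alpha$ are non-decreasing in $x$.
\end{itemize}
\end{defi}

The $\Phi_\alpha$ are determined by the $h_{a,s}$. Conditions (i)--(iii) are the Bethe--Takahashi equations, integrated in $x$, for the non-negative densities
$$\rho_\alpha=\prt_x\Phi_\alpha,\qquad\bar\rho_\alpha=\prt_x(Y_\alpha-\Phi_\alpha).$$
For strings, which of the two is called the density of holes depends on the reference state of the Bethe ansatz.

For instance, the Yang--Gaudin gas has $(M,N)=(0,2)$, $\II=\{(a,1):a\ge1\}$ and $h_{a,2}=0$. The density of $a$-strings is $\bar\rho_{a,1}$. Solving (ii) by Fourier transform gives the usual equations \cite{Tak,MBPC}
\begin{gather*}
\rho_0+\bar\rho_0=\frac1{2\pi}+\sum_bK_b*\bar\rho_{b,1},\qquad
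\rho_{a,1}+\bar\rho_{a,1}=K_a*\rho_0-\sum_bK_{ab}*\bar\rho_{b,1},\\
K_{ab}=(1-\delta_{ab})K_{|a-b|}+2K_{|a-b|+2}+\dots+2K_{a+b-2}+K_{a+b}.
\end{gather*}

By (iii) we can write
$$\Phi_\alpha(\lda,x)=\cn^p_\alpha\big(\lda,Y_\alpha(\lda,x)\big),$$
where $\cn^p_\alpha(\lda,\cdot)$ is non-decreasing and $1$-Lipschitz. We extend it by constants outside the range of $Y_\alpha(\lda,\cdot)$.

\begin{defi}
A profile $p_t$ is the GHD evolution of $p$ at time $t$ if, for almost every $\lda$ and all $y$,
\begin{equation}\label{ghd}
\cn_0^{p_t}(\lda,y)=\cn_0^p(\lda,y-\lda t/\pi),\qquad\cn^{p_t}_\alpha(\lda,y)=\cn^p_\alpha(\lda,y)\quad(\alpha\in\II).
\end{equation}
\end{defi}

This is the nested version of the formulation in \cite{DSY,HD}. It says that $\Phi_\alpha$ depends on $(x,t)$ only through $Y_\alpha-\delta_{\alpha0}\lda t/\pi$. Hence, wherever the heights are smooth,
$$\prt_t\rho_\alpha+\prt_x(v_\alpha\rho_\alpha)=0,\qquad\prt_t\bar\rho_\alpha+\prt_x(v_\alpha\bar\rho_\alpha)=0 .$$
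Here $v_\alpha\rho_\alpha$ and $v_\alpha\bar\rho_\alpha$ solve the Bethe--Takahashi equations with the source $1/2\pi$ replaced by $2\lda/2\pi$. For $(M,N)=(0,2)$ these are the equations of \cite{MBPC}.

\begin{theo}\label{main}
Let $\omega_L$, with $L\to\infty$, be a sequence of density matrices on $\cf$, supported on $\hn\le C_0L$ and such that
$$\omega_L(H)\le C_0L,\qquad\lim_{R\to\infty}\limsup_{L\to\infty}\frac1L\,\omega_L(\hn_{<-RL}+\hn_{>RL})=0 .$$
After passing to a subsequence, there is a random profile $p$ with the following properties. For each $t\in\RR$, its GHD evolution $p_t$ exists almost surely and is unique. For all height observables $\hf^1,\dots,\hf^l$ and all times $t_1,\dots,t_l$,
\begin{equation}\label{limit}
\lim_{L\to\infty}\omega_L\big(\hf^1_{t_1}\cdots\hf^l_{t_l}\big)=\mathbb E\big[f^1(p_{t_1})\cdots f^l(p_{t_l})\big],
\end{equation}
where $f(p)$ is the corresponding value $m(x)$ or $h_{a,s}(\lda,x)$ of the profile. No subsequence is needed if the limits exist when all the times are $0$.
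\end{theo}

In particular, if the heights satisfy a law of large numbers at time $0$, they satisfy one at every time, and the limit solves GHD. We will also see that $\Phi_0(\cdot,x')-\Phi_0(\cdot,x)$ is the rapidity distribution, divided by $L$, of the gas cut out of $[Lx,Lx']$. This is what a free expansion of that piece measures.

\section{Charges and string operators\label{sec3}}

In this section $k_1,\dots,k_n$ are fixed real numbers. The symbols $O(\cdot)$ and $o(\cdot)$ refer to operator norms as $n\to\infty$. They are uniform in the $k_j$ and in the real spectral parameters. Here and below, constants may depend on $M$, $N$ and on the nodes considered.

For two monodromy matrices we write $T\circ T'=(T\otimes1)(1\otimes T')$, a map from $W\otimes W'\otimes\cf$ to $\cf\otimes W\otimes W'$. The RTT relation (see appendix) reads
\begin{equation}\label{rtt}
\cR(\lda-\mu)\;T(\lda)\circ T'(\mu)=T'(\mu)\circ T(\lda)\;\cR(\lda-\mu).
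\end{equation}

\subsection{Charges}

Define
$$G=(2\pi i)^{-1}T^{-1}\prt_\lda T,\qquad\tilde G=TGT^{-1},\qquad Q=\tau G .$$
If $T_{<j}$ is the product of the first $j-1$ factors of $T$, and $\Pi_j$ is $\Pi$ acting on $W$ and site $j$, then
\begin{equation}\label{G}
G(\lda)=\sum_jK_{a+s}(\lda-k_j)\,T_{<j}^{-1}\Pi_jT_{<j}.
\end{equation}
Hence $0\le G(\lda)\le\sum_jK_{a+s}(\lda-k_j)$ for real $\lda$. The lower bound is attained if $a=0$ and the upper bound if $s=0$. For $a,s\ge1$ we also define
$$\TT(\lda)=T(\lda-\tfrac i2)\circ T(\lda+\tfrac i2),\qquad\TT'(\lda)=T(\lda+\tfrac i2)\circ T(\lda-\tfrac i2).$$
These are regular because $\kappa\ge1$. Since $T(\bar\lda)^\dagger=T(\lda)^{-1}$, we have $\TT'=(\TT^\dagger)^{-1}$ for real $\lda$.

\begin{prop}\label{charges}
\begin{itemize}
\item[(i)] $G=Q+O(1)$ and $\tilde G=Q+O(1)$.
\item[(ii)] $\prt_\lda Q=O(n)$. Deleting the first site changes $Q$ by $O(1)$.
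\item[(iii)] If $T'(\mu)$ is the matrix $T(\mu)$ or $\TT(\mu)$ of any node, then $[Q(\lda),T'(\mu)]=o(n)\|T'(\mu)\|$.
\end{itemize}
\end{prop}

\prf (i) Take $T'=T$ in (\ref{rtt}) and differentiate in $\lda$ at $\lda=\mu$. As $\cR(0)=1$, we get $G\otimes1-1\otimes\tilde G=O(1)$ on $W\otimes V^{\otimes n}\otimes W$. Partial traces give (i). It follows that $[Q(\lda),T(\lda)]=O(1)$.

(ii) The derivative of $T_{<j}^{-1}\Pi_jT_{<j}$ is $2\pi i\,T_{<j}^{-1}[\Pi_j,\tilde G_{<j}]T_{<j}$. This is $O(1)$ by (i), since $Q_{<j}$ commutes with $\Pi_j$. The second claim follows from (i) and the analogue of (\ref{G}) for $\tilde G$, in which only one term involves the first site.

(iii) Suppose $|\lda-\mu|\ge\delta$, so that $\cR^{\pm1}$ and $\prt\cR$ are bounded. Differentiating (\ref{rtt}) in $\lda$ and using (i) gives $\|[Q(\lda),T(\lda)\circ T'(\mu)]\|\le C_\delta\|T'\|$. The same bound then holds for $[Q(\lda),T'(\mu)]$. By (ii), the bound $(C\delta n+C_\delta)\|T'\|$ holds for all $\lda,\mu$.
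\finprf

\subsection{String operators}

Fix a node with $a,s\ge1$, and take $W'=W$. We put $\tilde R(u)=(1+iu)\cR(u)$ and
$$J=\cR(-i),\qquad\dot J=\frac{\prt\cR(-i)}{2\pi i},\qquad I=\tilde R(i),\qquad\dot I=\frac{\prt\tilde R(i)}{2\pi i}.$$
The following facts are explained in the appendix. There is an orthogonal decomposition $W\otimes W=E^r\oplus E^c$ into $gl(M|N)$-modules. Both summands are non-zero at a node of $\II$, and exactly one is non-zero at a border node. The four matrices above are hermitian and block diagonal, with
$$J>0,\ \ I=0,\ \ \dot I>0\ \text{ on }E^r;\qquad J=0,\ \ I>0,\ \ \dot J<0\ \text{ on }E^c .$$
By (\ref{rtt}), $\TT$ preserves $E^c$. We define the \emph{string operator} $A(\lda):E^r\otimes\cf\to E^c\otimes\cf$ by
\begin{equation}\label{block}
\TT=\begin{pmatrix}U^r&0\\U^cA&U^c\end{pmatrix}.
\end{equation}
After constant changes of basis,
\begin{equation}\label{Tsys}
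U^r=T_{a,s-1}(\lda)\circ T_{a,s+1}(\lda),\qquad U^c=T_{a-1,s}(\lda)\circ T_{a+1,s}(\lda).
\end{equation}
So $U^r$, $U^c$ and their inverses are $O(1)$, and Property \ref{charges} gives
\begin{equation}\label{dU}
(2\pi i)^{-1}\prt_\lda U^\bullet=U^\bullet Q^\bullet+o(n)=Q^\bullet U^\bullet+o(n),\qquad\bullet=r,c .
\end{equation}

Let $\Sigma\ge0$ be $-\dot J$ on $E^c$ and $0$ on $E^r$. Let $\Sigma'\ge0$ be $\dot I$ on $E^r$ and $0$ on $E^c$. Let $G_\pm=G(\lda\pm i/2)$ act on the second copy of $W$ and on the sites. Note that $G_+=G_-^\dagger$.

\begin{lem}\label{ident}
We have $U^{c\dagger}\Sigma U^c=\Sigma$ and
\begin{align}
JQ^r-G_-J-JG_+&=\TT^\dagger\Sigma\TT+o(n)&&\text{if }E^r\ne0,\label{id1}\\
G_+I+IG_--IQ^c&=\TT'^\dagger\Sigma'\TT'+o(n)&&\text{if }E^c\ne0.\label{id2}
\end{align}
\end{lem}

\prf Write (\ref{rtt}) as $\cR\Theta=\Theta'\cR$. Differentiate it in $\lda$, add the identity $\cR\prt_\mu\Theta=2\pi i\,\Theta'\cR G(\mu)$, and multiply by $\Theta'^{-1}$:
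$$2\pi i\big(G(\lda)\cR+\cR G(\mu)\big)=\Theta'^{-1}(\prt\cR)\Theta-\prt\cR+\cR\,\Theta^{-1}(\prt_\lda+\prt_\mu)\Theta .$$
The last term also equals $\Theta'^{-1}\big((\prt_\lda+\prt_\mu)\Theta'\big)\cR$. The same holds with $\tilde R$ in place of $\cR$. We take $(\Theta,\Theta')=(\TT,\TT')$ for $\cR$ and $(\Theta,\Theta')=(\TT',\TT)$ for $\tilde R$. With $\Gamma=(2\pi i)^{-1}\TT^{-1}\prt_\lda\TT$, this gives
\begin{align*}
G_-J+JG_+&=\TT^\dagger\dot J\TT-\dot J+J\Gamma,\\
G_+I+IG_-&=\TT'^\dagger\dot I\TT'-\dot I+\Gamma I .
\end{align*}
The $E^c$ diagonal block of the first line is $U^{c\dagger}\Sigma U^c=\Sigma$. The matrix $\Gamma$ is lower triangular, so $J\Gamma=JQ^r+o(n)$ and $\Gamma I=IQ^c+o(n)$ by (\ref{dU}). Finally, the $E^r$ block of $\dot J$ meets only the bounded diagonal blocks of $\TT$, and the $E^c$ block of $\dot I$ only those of $\TT'$.
\finprf

These two identities express the positivity of the densities of strings and of holes. Together they bound $A$ at each $\lda$, by the following fact of linear algebra.

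\begin{lem}\label{cone}
For a node of $\II$ there is a constant $C$ with the following property. If $z\in{\rm End}\,W$, acting on the second factor, satisfies $zJ+Jz^\dagger\ge-1$ and $z^\dagger I+Iz\le1$, then $\|zJ+Jz^\dagger\|\le C$.
\end{lem}

\prf We first show that $zJ+Jz^\dagger\ge0$ and $z^\dagger I+Iz\le0$ force both expressions to vanish. The first is zero as a form on $E^c$, so it annihilates $E^c$. Thus $z^\dagger E^c\subset E^c$ and $zE^r\subset E^r$. The inequalities then show that the eigenvalues of $z|_{E^r}$ have real part $\ge0$, and those of $z^\dagger|_{E^c}$ have real part $\le0$.

The smallest subspace $W_0$ with $E^r\subset W\otimes W_0$ is a non-zero $gl(M|N)$-submodule of $W$, hence equals $W$. If an eigenvalue $\zeta$ of $z$ were not an eigenvalue of $z|_{E^r}$, we would have $E^r=(z-\zeta)E^r\subset W\otimes(z-\zeta)W$, which is therefore impossible. The same argument applies to $z^\dagger$ and $E^c$. So all eigenvalues of $z$ are imaginary. Then ${\rm tr}_{E^r}J^{-1}(zJ+Jz^\dagger)=0$, whence $zJ+Jz^\dagger=0$. Similarly $z^\dagger I+Iz=0$.

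If the lemma failed, there would be an unbounded sequence of solutions orthogonal to the real subspace where both expressions vanish. A limit of the normalized sequence would contradict what we have just shown.
\finprf

Let $\mathcal G$ be the space of functions with smooth compactly supported Fourier transform. The map $D\phi=\phi(\cdot+i/2)+\phi(\cdot-i/2)$ is a bijection of $\mathcal G$, with inverse $\fs\,*$. At each node of $\II$ we fix $e\in E^r$ with $\langle e,Je\rangle=1$.

\begin{prop}\label{strings}
At a node of $\II$,
\begin{equation}\label{Abound}
\|A(\lda)\|\le C(n+1)^{1/2},\qquad\|\prt_\lda A(\lda)\|\le C(n+1)^{3/2},
\end{equation}
and for $\phi\in\mathcal G$,
\begin{align}
\int\big(\phi\,Q^r-(D\phi)Q\big)d\lda&=\int\phi\,\langle e|A^\dagger\Sigma A|e\rangle\,d\lda+o(n),\label{pos1}\\
\int\big((D\phi)Q-\phi\,Q^c\big)d\lda&\ge-o(n)\qquad\text{if }\phi\ge0.\label{pos2}
\end{align}
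At a border node, the left-hand side that is defined is $o(n)$.
\end{prop}

\prf By Lemma \ref{ident}, Lemma \ref{cone} applies to $z=-\langle\psi|G_-|\psi\rangle/(C(n+1))$ for every unit vector $\psi\in V^{\otimes n}$. Then (\ref{id1}) gives $\TT^\dagger\Sigma\TT=O(n)$, which is the first bound. The derivative $\prt_\lda\TT$ is a sum of $n$ terms. Each is a product of three triangular matrices, for the sites before $j$, the site $j$ and the sites after $j$. Their diagonal blocks are $O(1)$ and their off-diagonal blocks are $O(\sqrt n)$, so the same is true of the product. This gives the second bound.

Since $G(\lda)$ is analytic for $|{\rm Im}\,\lda|<1$, Property \ref{charges}(i) gives
$$\int\phi\,G_\pm\,d\lda=\int\phi(\lda\mp\tfrac i2)\,Q(\lda)\,d\lda+O(1).$$
Integrating (\ref{id1}) and (\ref{id2}) against $\phi$ now yields (\ref{pos1}) and (\ref{pos2}). At a border node, the matrix $\Sigma$ or $\Sigma'$ in the relevant identity is zero.
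\finprf

\subsection{The ZF annihilation operator}

For $\alpha=0$, the string operator is replaced by a ZF generator. Set
$$Z(\lda)F=F(\lda,\cdot),\qquad Z'(\lda)F=F(\cdot,\lda)=T_{1,1}(\lda)Z(\lda)F .$$
Then $\int\phi\,Z^\dagger Z\,d\lda=\sum_j\phi(k_j)$. To treat all species together, we put for $\alpha=0$
$$A=Z,\quad E^r=\CC,\quad E^c=V,\quad U^r=1,\quad U^c=T_{1,1},\quad\Sigma=1,\quad e=1 .$$
We will need a Pauli principle for narrow wave packets.

\begin{lem}\label{pauli}
Let $\varphi$ be a normalized scalar function supported in $[k_0-w,k_0+w]$, and let $Z(\varphi)=\int\bar\varphi Z\,d\lda$. Then $\|Z(\varphi)\|^2\le1+Cnw^2$ on $n$-particle states.
\end{lem}

\prf Let $\varpi$ be the projection on $\varphi$ in the variable $k_1$. The operator $X=Z(\varphi)^\dagger Z(\varphi)$ is $n$ times the compression of $\varpi$ to the invariant vectors. Sorting the permutations according to whether they fix $1$, we find, with $L^2$ norms,
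$$\|XF\|^2=n\|\varpi F\|^2+n(n-1)\langle\varpi F,\pi(s_1)\varpi F\rangle .$$
Write $\varpi F=\varphi(k_1)f(k_2)$, where $f$ takes values in the functions of the other variables. The last scalar product is
$$\iint\bar\varphi(k_1)\varphi(k_2)\langle f(k_2),S(k_2-k_1)f(k_1)\rangle\,dk_1dk_2 .$$
Now $S(u)=-1+uS'(0)+O(u^2)$. With $f_0=\int\bar\varphi f$, the integral is therefore at most
$$-\|f_0\|^2+Cw\|f_0\|\|f\|+Cw^2\|f\|^2\le C'w^2\|f\|^2 .$$
Thus $X^2\le(1+C'nw^2)X$.
\finprf

\section{Localization in space\label{sec4}}

An operator is \emph{left-local} at $x$ if its matrix entries in the auxiliary spaces have the form $O\otimes1$ in (\ref{fact}). It is \emph{right-local} if they have the form $1\otimes O$. We denote by $P_x$ and $P'_x$ the projections on $\cf(-\infty,x)$ and $\cf(x,\infty)$. We will often use the following remark: \emph{an identity or inequality between left-local operators holds as soon as it holds on the range of $P_x$}, and likewise on the right. All operators below are bounded for each particle number and are applied to finite-particle vectors.

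\subsection{One-sided causality}

For states with $n$ and $n'$ particles, define the associative product
$$F\star F'=\frac1{n!\,n'!}\sum_{w\in S_{n+n'}}\pi(w)(F\otimes F').$$
Taking the adjoint of the map $F\mapsto\check F|_{C_n}$ shows that a wave function $\psi$, extended by zero outside $C_n$, corresponds to $F=\sum_w\pi(w)\hat\psi$. Hence $\star$ reduces to concatenation on $\cf(-\infty,x)\times\cf(x,\infty)$.

\begin{lem}\label{causal}
\begin{itemize}
\item[(i)] $F\in\cf(x,\infty)$ if and only if $\check F$ vanishes on the half-space $x_1<x$ of $\RR^n$. Likewise $F\in\cf(-\infty,x)$ if and only if $\check F$ vanishes for $x_n>x$.
\item[(ii)] For real $\lda$, $T(\lda)$ preserves each subspace $\{\hn_{>x}\ge j\}$.
\item[(iii)] If $O$ is left-local, so are $T^{-1}OT$ and $\TT^{-1}O\TT$. If $O$ is right-local, so is $TOT^{-1}$.
\end{itemize}
\end{lem}

\prf We have $S(u)=P-(1+P)\int_0^\infty e^{-r+iur}dr$. So $\pi(s_j)$ sends a point of the support of $\check F$ with coordinates $(x_j,x_{j+1})$ to points with coordinates $(x_{j+1}+r,x_j-r)$, $r\ge0$. For a one-particle function $f$,
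$$F\star f=\sum_{j=1}^{n+1}\pi(s_j\cdots s_n)(F\otimes f).$$
In each term, the first coordinate is either that of $\check F$ or at least that of $f$. By induction, if the $f_j$ are supported in $(x,\infty)$, the inverse Fourier transform of $f_1\star\dots\star f_n$ vanishes for $x_1<x$. Such products therefore lie in $\cf(x,\infty)$. They span a dense subspace of it, because those with ordered supports already do. This proves the first half of (i). By associativity it also shows that the map $F\mapsto F\star f$ is right-local when $f$ is supported in $(x,\infty)$. In the rest of the proof, $f$ and $f_j$ are such functions.

Since $T$ commutes with $\pi$, we obtain $T(F\star f)$ from $TF$ in two steps. We apply $R(\lda-k)$ to the auxiliary vector and $f$, and then $\star$-multiply by the resulting one-particle function. As
$$\frac{\lda-k-i\kappa}{\lda-k+i\kappa}=1-2\kappa\int_0^\infty e^{-\kappa r+i(\lda-k)r}dr,$$
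this function is a superposition of right translates of $f$. So the two steps form a right-local operation which adds a particle on the right of $x$. This proves (ii), because the vectors $F\star f_1\star\dots\star f_j$ span $\{\hn_{>x}\ge j\}$.

It also shows that $T^{-1}OT$ commutes with all the maps $\star f$ when $O$ is left-local. The same holds for its adjoint. Hence $T^{-1}OT$ preserves $\cf(-\infty,x)$, the orthogonal complement of the ranges of these maps, and it is the left-local extension of its restriction to that space. The claim for $\TT$ follows by analytic continuation in $\lda$ and iteration. The remaining statements are mirror images.
\finprf

By Lemma \ref{causal}, $q(x)$ is non-negative. It is left-local at $x$, because $2\pi q=\hn_{<x}-T^{-1}\hn_{<x}T$. Similarly $Tq(x)T^{-1}$ is right-local. The boost $\exp(i\theta\sum_jx_j)$ shifts all rapidities by $\theta$, so $[\sum_jx_j,T]=-i\prt_\lda T$. Therefore
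$$\int_\RR q(\lda,x)\,dx=G(\lda).$$
This holds first as a form on Schwartz functions $F$, and then everywhere by positivity. In particular $\hat h(\lda,\infty)=Q(\lda)/L$.

Let $G^<(x)$ and $G^>(x)$ be the integrals of $q$ over $(-\infty,x)$ and $(x,\infty)$, and put $\tilde G^\lessgtr=TG^\lessgtr T^{-1}$. Then $G^<$ is left-local and $\tilde G^>$ is right-local. Since $G\le C\hn$, we get
\begin{equation}\label{Gloc}
0\le G^<(x)\le C\hn_{<x},\qquad0\le\tilde G^>(x)\le C\hn_{>x}.
\end{equation}
Averaging (\ref{q}) over $[x-d,x]$, or its conjugate by $T$ over $[x,x+d]$, gives for every $d>0$
\begin{equation}\label{push}
\begin{aligned}
\hn_{>x}&\le T^{-1}\hn_{>x}T\le\hn_{>x-d}+C\hn/d,\\
\hn_{<x}&\le T\hn_{<x}T^{-1}\le\hn_{<x+d}+C\hn/d .
\end{aligned}
\end{equation}
Finally, $\tilde G^>(x)$ commutes with $\hn_{>x}$, so (\ref{Gloc}) implies
\begin{equation}\label{Gright}
\|G^>(x)\psi\|\le C\|\hn_{>x}T\psi\|\le C\|\hn_{>x}\psi\|+C'\|q(x)\psi\| .
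\end{equation}

\subsection{Splitting of the string operators}

For any species $\alpha$, let $A_x$ be the left-local operator that agrees with $P_xAP_x$ on $\cf(-\infty,x)$.

\begin{prop}\label{split}
There is a right-local operator $B_x(\lda)$ such that
\begin{equation}\label{AB}
A=A_x+(U^c)^{-1}B_xU^r .
\end{equation}
For $\alpha\in\II$, for every $\lda$ and for $j=0,1$,
\begin{equation}\label{Bbound}
\|A_x\psi\|\le C\|(\hn_{<x}+1)^{1/2}\psi\|,\qquad\|\prt_\lda^jB_x\psi\|\le C\|(\hn_{>x}+1)^{j+1/2}\psi\| .
\end{equation}
For $\alpha=0$, these bounds hold with $j=0$ in the norm of $L^2(d\lda)$. In that norm, for $x<x'$ and $\psi\in\cf(-\infty,x')$,
\begin{equation}\label{B0}
\|(i\prt_\lda-x')B_x\psi\|\le C\|(x'-x+\hn_{>x}+1)^{3/2}\psi\| .
\end{equation}
\end{prop}

\prf Let $\alpha\in\II$ and let $O$ be left-local. The operators $O^\bullet=(U^\bullet)^{-1}OU^\bullet$, $\bullet=r,c$, are left-local and hence commute with $P_x$. By (\ref{block}), the off-diagonal block of $\TT^{-1}O\TT$ is $O^cA-AO^r$, so this operator is left-local too. Compressing it with $P_x$ shows that it equals $O^cA_x-A_xO^r$. Thus
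$$O^c(A-A_x)=(A-A_x)O^r .$$
This means that $B_x=U^c(A-A_x)(U^r)^{-1}$ commutes with all left-local operators, so it is right-local. It is then enough to check the bounds for $B_x$ on $\cf(x,\infty)$, where $\hn_{>x}=\hn$, and the bound for $A_x$ on $\cf(-\infty,x)$. There they follow from (\ref{Abound}) and $\prt_\lda U^\bullet=O(n)$.

Now let $\alpha=0$. Sorting the terms of $F\star F'$ according to the factor that supplies the first variable gives
$$Z(F\star F')=(ZF)\star F'+T_{1,1}^{-1}(F\star Z'F').$$
By Lemma \ref{causal}(i), $Z$ preserves $\cf(-\infty,x)$ and $Z'$ preserves $\cf(x,\infty)$. So (\ref{AB}) holds with $A_x=Z\otimes1$ and $B_x=1\otimes Z'$, and the bounds with $j=0$ are clear.

For (\ref{B0}), take $\psi\in\cf(x,x')$ with $n$ particles, and let $z=i\prt_\lda$. By Lemma \ref{causal}(i), $Z'\psi$ has spectrum in $z\le x'$, and $Z\psi$ has spectrum in $z\ge x$. Thus $e^{i\lda x}Z\psi$ is in the Hardy space of the lower half-plane. Moreover $Z'=T_{1,1}Z$, and $\|T_{1,1}(\lda-i\eta)\|\le e^{3\eta n}$ for $0\le\eta\le1/2$. Therefore
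$$\|e^{\eta(x-z)}Z'\psi\|\le e^{3\eta n}\sqrt n\,\|\psi\| .$$
The choice $\eta=1/(n+2)$ gives (\ref{B0}).
\finprf

\subsection{Asymptotic commutativity}

From now on we work on the subspace $\hn\le C_0L$. A position $x$ attached to $A_x$, $B_x$, $P_x$, $P'_x$, $q$, $G^\lessgtr$ or to the notion of locality stands for the point $Lx$. We write $\hf(x)$ for either $\hat m(x)$ or $\hat h_{a,s}(\lda,x)$. These operators are uniformly bounded, left-local at $x$ and non-decreasing in $x$.

\begin{defi}
A family of operators $\mathcal E(x)$, depending on $L$, is negligible if
$$\mathcal E(x)^\dagger\mathcal E(x)\le CL^{-1}\,\hn_{[Lx-C\sqrt L,\,Lx+C\sqrt L]}+\epsilon_L ,$$
where $C$ and $\epsilon_L\to0$ depend neither on $x$ nor on the spectral parameters.
\end{defi}

Negligible families are stable under sums, partial traces and left multiplication by bounded families. By (\ref{push}) with $d=\sqrt L$, they are also stable under right multiplication by $T^{\pm1}$. A left-local $\mathcal E(x)$ is negligible as soon as $\mathcal E(x)P_x$ is, and likewise on the right. For bounded $\chi$ of compact support, the Cauchy--Schwarz inequality gives
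\begin{equation}\label{avg}
\sup_{\|\psi\|=1}\int|\chi(x)|\,\|\mathcal E(x)\psi\|\,dx\to0 .
\end{equation}
Hence an integral against $\chi$ tends to $0$ in norm if its integrand is a bounded family multiplied by $\mathcal E(x)$ on the right, or by $\mathcal E(x)^\dagger$ on the left.

\begin{lem}\label{negl}
Let $U$ be $1$, or a product of one or two monodromy matrices at a real point.
\begin{itemize}
\item[(i)] $(\hf(\infty)-\hf(x))UP_x$ and $U^{-1}\hf(x)U-\hf(x)$ are negligible.
\item[(ii)] There is a right-local $\tilde f(x)$, with $0\le\tilde f(x)\le C\hn_{>Lx}/L$, such that $\hf(\infty)-\hf(x)-\tilde f(x)$ and $(\hf(\infty)-\tilde f(x))P'_x$ are negligible.
\item[(iii)] $\hat h(\lda,x)-\hat h(\mu,x)$ is $O(|\lda-\mu|)$ up to a left-local negligible term. For $x<x'$,
$$\hf(x')-\hf(x)\le C\big(\hat m(x')-\hat m(x-L^{-1/2})+L^{-1/2}\big).$$
\end{itemize}
\end{lem}

\prf (i) The first claim follows from (\ref{Gloc}), (\ref{push}) and $(G^>)^2\le CLG^>$. The second operator is left-local. On the range of $P_x$, the first claim allows us to replace $\hf(x)$ by $\hf(\infty)$ in it. We conclude with Property \ref{charges}(iii).

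(ii) For $\hat m$ this is trivial. For $\hat h$ take $\tilde f=\tau\tilde G^>/L$. The mirror image of the first claim in (i) says that $L^{-1}\tilde G^<U^{-1}P'_x$ is negligible. With Property \ref{charges}(i), this gives the last claim. Next, $\tilde G^>/L-T\tilde fT^{-1}$ is right-local. On the range of $P'_x$ it equals $(\tilde G-TQT^{-1})/L=O(1/L)$ up to negligible terms, so it is negligible. Conjugating by $T$ and applying $\tau$ gives the other claim.

(iii) All the operators are left-local, at $x$ in the first statement and at $x'$ in the second. On the range of $P_x$, the first statement follows from (i) and Property \ref{charges}(ii). On the range of $P_{x'}$, the second follows from (\ref{Gloc}) and (\ref{push}).
\finprf

We call \emph{smeared heights} the operators $\hf(\infty)$ and $\hf(\chi)=\int\chi(x)\hf(x)dx$, where $\chi$ is real, bounded and compactly supported.

\begin{prop}\label{commute}
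As $L\to\infty$, the commutator of a smeared height with any of the following operators tends to $0$ in norm:
\begin{itemize}
\item[(i)] a monodromy matrix $T(\mu)$, uniformly in real $\mu$;
\item[(ii)] another smeared height;
\item[(iii)] $L^{-1/2}\gamma A$ with $\gamma\in C_c(\RR)$, seen as a map into $L^2(d\lda;E^c\otimes\cf)$.
\end{itemize}
\end{prop}

\prf For $\hf(\infty)$, (i) and (iii) follow from Property \ref{charges} and (\ref{Abound}). For $\hf(\chi)$, (i) follows from Lemma \ref{negl}(i) and (\ref{avg}).

(ii) We have $T(\mu)^{-1}T(\mu+u/L)=1+2\pi iuG(\mu)/L+O(u^2)$. Using (i), and letting first $L\to\infty$ and then $u\to0$, we see that every smeared height commutes asymptotically with every $\hf'(\infty)$. For $x<x'$, Lemma \ref{negl}(ii) gives
$$[\hf(x),\hf'(x')]=[\hf(x),\hf'(\infty)]+[\hf(x),\mathcal E(x')]$$
with $\mathcal E$ negligible. Integrate against $\chi(x)\chi'(x')$ over $x<x'$. The first term becomes the commutator of a smeared height with $\hf'(\infty)$. The second tends to $0$ by (\ref{avg}) in the variable $x'$. The region $x>x'$ is symmetric.

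(iii) Use (\ref{AB}) and put $\Delta_x=A-A_x$. Since $B_x$ commutes with $\hf(x)$,
$$[\hf(x),\Delta_x]=\Delta_x\,\mathcal E^r(x)-\mathcal E^c(x)\,\Delta_x,\qquad\mathcal E^\bullet=(U^\bullet)^{-1}\hf U^\bullet-\hf .$$
Here $\mathcal E^\bullet$ is negligible, and self-adjoint in the bases of (\ref{Tsys}). The commutator $[\hf(x),A_x]$ is left-local. On the range of $P_x$ it equals
$$P_x[\hf(\infty),A]P_x-\mathcal E^\dagger AP_x+P_xA\,\mathcal E,\qquad\mathcal E=(\hf(\infty)-\hf(x))P_x .$$
After multiplication by $L^{-1/2}\gamma$, the first term is $o(1)$. The left-local extensions of the other two are respectively the adjoint of a negligible family and a negligible family. We conclude with (\ref{avg}).
\finprf

\section{The hydrodynamic limit\label{sec5}}

Consider the $C^*$-algebra of bounded sequences of operators, indexed by $L$, modulo those that tend to $0$ in norm. By Property \ref{commute} and Lemma \ref{negl}(iii), the smeared heights generate a separable commutative unital subalgebra $\mathcal C$. A character $p$ of $\mathcal C$ is described by its values $m(\infty)$, $h_{a,s}(\lda,\infty)$ and by non-decreasing functions $m(x)$, $h_{a,s}(\lda,x)$. We call $p$ \emph{regular} if $m$ is continuous on $[-\infty,\infty]$ and
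\begin{equation}\label{reg}
m(-\infty)=0,\qquad\int h_{1,0}(\lda,\infty)\,d\lda=m(\infty).
\end{equation}
By Lemma \ref{negl}(iii) and (\ref{Gloc}), the $h_{a,s}$ are then Lipschitz in $\lda$ and vanish at $x=-\infty$. Their increments in $x$ satisfy $0\le\Delta h\le C\Delta m$.

We let operators act on $\cf\otimes\mathcal K$, where $\mathcal K$ is an arbitrary spectator Hilbert space. Unit vectors $\Psi_L$, defined along a subsequence, are \emph{sharp} at $p$ if $(\hf-f(p))\Psi_L\to0$ for all smeared heights. If $p$ is regular, the same then holds for the unsmeared heights, by monotonicity. Moreover $\mathcal E(x)\Psi_L\to0$ for every negligible $\mathcal E$ and every $x$.

\subsection{Positions of the quasi-particles}

Put $\varepsilon_0=-1$, and $\varepsilon_\alpha=1$ for $\alpha\in\II$. For $\phi\in C_c(\RR)$ and $u\in\RR$, we define the uniformly bounded operators
$$\mathcal O_\alpha(\phi,u)=\frac1L\int\phi(\lda)\,\langle e|A(\lda)^\dagger\,\Sigma\,A(\lda+\varepsilon_\alpha u/L)|e\rangle\,d\lda .$$

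\begin{prop}\label{static}
Let $\Psi_L$ be sharp at a regular character $p$. Then $p$ is a profile, and
\begin{equation}\label{wigner}
\langle\Psi_L,\mathcal O_\alpha(\phi,u)\Psi_L\rangle\to\int\phi(\lda)e^{2\pi iuy}\,d\nu^p_\alpha,\qquad d\nu_\alpha^p=\prt_y\cn^p_\alpha(\lda,y)\,d\lda\,dy .
\end{equation}
\end{prop}

\prf It is enough to prove convergence along an arbitrary free ultrafilter, and we take all limits in this sense. We drop the index $L$.

\smallskip\noindent\emph{Step 1: restrictions.} For $x<x'$, move the particles outside $[Lx,Lx']$ to the spectator space by means of (\ref{fact}). This turns $\Psi$ into a vector $\Psi^{x,x'}$ of $\cf(Lx,Lx')\otimes\mathcal K'\subset\cf\otimes\mathcal K'$. By left-locality and Lemma \ref{negl}(i), $\Psi^{-\infty,x'}$ is sharp, with heights $f(\min(\cdot,x'))$. By Lemma \ref{negl}(ii),
$$\big(Q(\lda)/L-\Delta h(\lda)\big)\Psi^{x,x'}\to0,\qquad\Delta h=h(\cdot,x')-h(\cdot,x).$$
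Give $E^c$ the scalar product defined by $\Sigma$. Let $\Delta\Phi_\alpha$ be the vague limit of the measures
$$L^{-1}\|A(\lda)(e\otimes\Psi^{x,x'})\|^2d\lda .$$

For $\alpha=0$ this is the limiting rapidity distribution, and its mass is at most $\Delta m$. By (\ref{G}), $\Delta h_{a,0}=K_a*\Delta\Phi_0$ and $\Delta h_{a,s}\le K_{a+s}*\Delta\Phi_0$. In particular $\Delta\Phi_0$ is additive in the interval. By (\ref{reg}), its mass is then exactly $\Delta m$.

For $\alpha\in\II$, Property \ref{strings} shows that $\Delta\Phi_\alpha$ has a bounded density, and that
$$\Delta h_\alpha=\fs*(\Delta h^r_\alpha-\Delta\Phi_\alpha),\qquad0\le\Delta\Phi_\alpha\le\Delta Y_\alpha .$$
It also gives the relations at the border nodes. So all the $\Delta\Phi_\alpha$ are increments of heights $\Phi_\alpha$. Definition \ref{profile} is verified, except for the bound $\Delta\Phi_0\le\Delta Y_0\,d\lda$.

\smallskip\noindent\emph{Step 2: the frequency of a slice.} Fix $\alpha$ and a real $\gamma\in C_c^\infty(\RR)$. Consider the following vectors and operator in $L^2(d\lda;E^c\otimes\cf\otimes\mathcal K)$:
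$$\xi(x)=L^{-1/2}\gamma A_x(e\otimes\Psi),\qquad\hat y=\frac{\varepsilon_\alpha}{2\pi iL}\,\prt_\lda ,$$
where $A_{-\infty}=0$ and $A_\infty=A$. We claim that $\Delta\xi=\xi(x')-\xi(x)$ satisfies
\begin{align}
\lim\|\Delta\xi\|&\le C(\Delta m)^{1/2},\label{sl1}\\
\lim\|(\hat y-Y_\alpha(\lda,x'))\Delta\xi\|&\le C(\Delta m+x'-x)^{3/2}\qquad(x,x'\text{ finite}).\label{sl2}
\end{align}
For $x=-\infty$, (\ref{sl1}) is the first bound in (\ref{Bbound}). Otherwise, both $A_x$ and $A_{x'}$ are left-local at $x'$. So we may replace $\Psi$ by $\Psi'=\Psi^{-\infty,x'}$, and (\ref{AB}) gives
$$\Delta\xi=L^{-1/2}\gamma\,P_{x'}(U^c)^{-1}B_x\psi,\qquad\psi=U^r(e\otimes\Psi').$$
By Property \ref{commute}(i), the heights take the same sharp values on $\psi$ as on $\Psi'$, for each $\lda$. In particular $\hn_{>Lx}/L$ takes the value $\Delta m$. Now (\ref{sl1}) follows from (\ref{Bbound}). For $\alpha\in\II$ this bound holds pointwise in $\lda$, and limits are integrated by dominated convergence.

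For (\ref{sl2}) we differentiate each factor. The derivative of $\gamma$ contributes $o(1)$, and $P_{x'}$ does not depend on $\lda$. Let first $\alpha\in\II$.
\begin{itemize}
\item The derivative of $B_x$ contributes at most $C(\Delta m)^{3/2}$, by (\ref{Bbound}).
\item By (\ref{dU}), the derivative of $U^r$ inserts $Q^r/L$ in front of $\Psi'$, where it takes the value $h^r(\lda,x')$.
\item The derivative of $(U^c)^{-1}$ inserts $-Q^c/L$ in front of $B_x\psi$. Split each of the two charges as $Q/L=\hat h(\lda,x)+\tau G^>(x)/L$. The first part commutes with $B_x$ and takes the value $h(\lda,x)=h(\lda,x')+O(\Delta m)$. The second part contributes at most $C(\Delta m)^{3/2}$ by (\ref{Gright}), because $q(x)/L$ is negligible by (\ref{push}) and commutes with $B_x$.
\end{itemize}
This proves (\ref{sl2}) with $Y_\alpha=h^r_\alpha-h^c_\alpha$.

For $\alpha=0$ we have $\psi=\Psi'$. By (\ref{B0}), the derivative of $B_x$ gives $x'/2\pi$ up to the allowed error. The derivative of $(U^c)^{-1}$ inserts $+Q_{1,1}/L$, which is treated as above. Here the bounds on $B_x$ are only in $L^2(d\lda)$. This is enough, because the bounds on negligible terms do not depend on $\lda$, and Lemma \ref{negl}(iii) lets us approximate $\hat h(\lda,x)$ by a step function of $\lda$.

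Finally, apply (\ref{AB}) and (\ref{Bbound}) to $\Psi^{-\infty,x}$. On this vector $L^{-1/2}\gamma(A-A_x)$ tends to $0$. Hence the measure $\|\xi(x)(\lda)\|^2d\lda$ converges to $\gamma^2\Phi_\alpha(\cdot,x)$.

\smallskip\noindent\emph{Step 3: summing the slices.} The bounded sequences of vectors, modulo null sequences, form a Hilbert space. On it, the bounded uniformly continuous functions of $\lda$ commute with the translations $e^{2\pi iu\hat y}$. On the closed subspace where these translations are continuous in $u$, they have a self-adjoint generator $y$, which commutes with the functions of $\lda$. By (\ref{sl1}) and (\ref{sl2}), all the $\xi(x)$ lie in this subspace and depend continuously on $x\in[-\infty,\infty]$. Moreover (\ref{sl2}) holds with $y$ in place of $\hat y$.

Fix $x$ and $\delta>0$. Since $Y_\alpha$ is non-decreasing in $x$, an increment over a finite interval on the right of $x$ satisfies
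$$\|\mathbf 1_{y\le Y_\alpha(\lda,x)-\delta}\,\Delta\xi\|\le C\delta^{-1}(\Delta m+\Delta x)^{3/2}.$$
Sum this over a partition of $[x,x']$. As $m$ is continuous, the sum tends to $0$ with the mesh. We let $x'\to\infty$ and $\delta\to0$, and argue in the same way on the left of $x$. The conclusion is that
\begin{equation}\label{supp}
\begin{aligned}
\xi(x)&\ \text{ has spectral support in }\ y\le Y_\alpha(\lda,x),\\
\xi(\infty)-\xi(x)&\ \text{ has spectral support in }\ y\ge Y_\alpha(\lda,x).
\end{aligned}
\end{equation}

For $\alpha=0$, $Y_0$ is strictly increasing in $x$. Approaching $x$ from the left, we may therefore make the first inequality in (\ref{supp}) strict. Thus
\begin{equation}\label{proj}
\xi(x)=\mathbf 1_{y<Y_\alpha(\lda,x)}\,\xi(\infty).
\end{equation}

For $\alpha\in\II$, $Y_\alpha$ may be constant on intervals that depend on $\lda$. We decompose the separable subspace generated by the $\xi(x)$ under $\lda$ and $y$ as a direct integral over $d\lda$. For almost every $\lda$, three properties hold in the fibre for all rational or infinite $x,x'$: the pointwise form of (\ref{sl1}), the inclusions (\ref{supp}), and $\|\xi_\lda(x)\|^2=\gamma(\lda)^2\Phi_\alpha(\lda,x)$. They extend to all $x,x'$ by continuity. Given $x$, let $x_0$ be the smallest point with $Y_\alpha(\lda,x_0)=Y_\alpha(\lda,x)$. The previous argument gives (\ref{proj}) at $x_0$ in this fibre. Also $\Phi_\alpha(\lda,x_0)=\Phi_\alpha(\lda,x)$, by Step 1.

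In both cases, the part of $\xi(\infty)$ in the region $y<Y_\alpha(\lda,x)$ has $\lda$-distribution $\gamma^2\Phi_\alpha(\cdot,x)$. Hence the joint spectral measure of $(\lda,y)$ in $\xi(\infty)$ is $\gamma^2\nu_\alpha$, where $\nu_\alpha$ is the image of $d_x\Phi_\alpha$ under $(\lda,x)\mapsto(\lda,Y_\alpha(\lda,x))$. Choosing $\gamma=1$ near the support of $\phi$, we obtain the limit (\ref{wigner}) with the measure $\nu_\alpha$.

\smallskip\noindent\emph{Step 4: the Pauli bound.} Let $\varphi$ be a fixed smooth bump function, rescaled to the width $w=L^{-2/3}$ and normalized. Put $\varphi_{k,z}(\lda)=e^{-2\pi iLz\lda}\varphi(\lda-k)$, and consider the measures $\|Z(\varphi_{k,z})\Psi\|^2dk\,dz$. We have $w\to0$ and $Lw\to\infty$. By Plancherel's formula, the integral of $\phi(k)e^{2\pi iuz}$ against these measures is therefore $\langle\Psi,\mathcal O_0(\phi,u)\Psi\rangle+o(1)$. So they converge vaguely to $\nu_0$. By Lemma \ref{pauli}, their densities are at most $1+o(1)$. Thus $\nu_0\le d\lda\,dy$, that is, $\Delta\Phi_0\le\Delta Y_0\,d\lda$. So $p$ is a profile and $\nu_\alpha=\nu^p_\alpha$.
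\finprf

\subsection{Uniqueness}

\begin{lem}\label{unique}
A profile $p$ is determined by the measures $\nu^p=(\nu^p_\alpha)$.
\end{lem}

\prf Take two profiles with the same functions $\cn_\alpha$. Fix a finite $x$, and denote differences by $\delta$. Since $\cn_\alpha$ is non-decreasing and $1$-Lipschitz, $\delta\Phi_\alpha=\vartheta_\alpha\,\delta Y_\alpha$ with $0\le\vartheta_\alpha(\lda)\le1$.

By Definition \ref{profile}(i), $\delta h_{a,s}(\lda)\to0$ as $a+s+|\lda|\to\infty$. So $|\delta h_{a,s}(\lda)|$ attains a maximum $\mu$ over $\lda\in\RR$ and the nodes with $a,s\ge1$. On the remaining nodes, $\delta h_{0,s}=0$ and $|\delta h_{a,0}|=|K_a*(\vartheta_0\,\delta h_{1,1})|\le\mu$. At every node with $a,s\ge1$, Definition \ref{profile}(ii) gives
$$\delta h=\fs*\big((1-\vartheta)\,\delta h^r+\vartheta\,\delta h^c\big),$$
where $\vartheta$ is $0$ or $1$ at a border node. The bracket is bounded by $2\mu$ and tends to $0$ at infinity. The kernel $\fs$ is strictly positive and has integral $1/2$. If $\mu>0$, it follows that $|\delta h|<\mu$ everywhere, a contradiction. Hence $\mu=0$, and then $\delta\Phi_0$, $\delta h_{a,0}$ and $\delta m$ vanish too.
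\finprf

\subsection{Proof of Theorem \ref{main}}

Write $\omega_L$ as the state of a unit vector of $\cf\otimes\mathcal K$, and fix a free ultrafilter. These vectors define an element $\Psi$ of the Hilbert space $\mathcal H$ of bounded sequences modulo null sequences. The algebra $\mathcal C$, the operators $\mathcal O_\alpha(\phi,u)$ and the unitaries $\mathcal U_t=(e^{-iLtH})_L$ act on $\mathcal H$. Let $\mathcal H_{\rm reg}$ be the spectral subspace of $\mathcal C$ associated with the Borel set of regular characters. By monotonicity, each unsmeared height $\hf$ acts on $\mathcal H_{\rm reg}$ as the function $f(p)$.

\smallskip\noindent\emph{The state stays regular.} We show that $\mathcal U_t\Psi\in\mathcal H_{\rm reg}$ for all $t$, using the conservation of $\hn$ and $H$. First,
$$0\le\hn-\int_{-R}^RQ_{1,0}\,d\lda\le C\Big(\frac{\hn}R+\frac H{R^2}\Big).$$
So the second condition in (\ref{reg}) holds almost surely.

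Next, let $\chi$ be smooth, equal to $0$ on $[-R,R]$ and to $1$ outside $[-2R,2R]$, with $|\chi'|\le2/R$. The expectation of $L^{-1}\sum_j\chi(x_j/L)$ changes in macroscopic time at a rate of at most $4\big(\omega_L(\hn)\omega_L(H)\big)^{1/2}/(RL)\le4C_0/R$. So almost surely no mass is lost at $x=\pm\infty$.

Finally, cut the line into boxes $b$ of microscopic length $\ell$. Let $\epsilon(\ell)$ be the ground state energy of $-\prt_1^2-\prt_2^2+2\delta(x_1-x_2)$ on $[0,\ell]^2$ with Neumann conditions, so that $\epsilon(\ell)\sim2/\ell$ as $\ell\to0$. Neumann bracketing, with the particles of each box grouped in pairs, gives
$$H\ge\tfrac12\epsilon(\ell)\,\Xi,\qquad\Xi=\sum_b(\hn_b-1)_+ .$$
On the other hand, $\hat m(x')-\hat m(x)\le(x'-x)/\ell+(2+\Xi)/L$ for all $x<x'$ simultaneously. So the largest jump of $m$ has expectation at most $2C_0/\epsilon(\ell)$ for every $\ell$. Thus $m$ is almost surely continuous.

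\smallskip\noindent\emph{The operators $\mathcal O$ are functions of the profile.} Let $X$ be the real or imaginary part of some $\mathcal O_\alpha(\phi,u)$. By Property \ref{commute}(iii), $X$ and $\mathcal C$ generate a separable commutative $C^*$-algebra. Any character of this algebra is realized, along a subsequence, by approximate joint eigenvectors. Indeed, let $X_j$ be self-adjoint generators of norm at most $1$, with values $c_j$. Then $\sum_j2^{-j}(X_j-c_j)^2$ is not invertible, so the bottom of its spectrum tends to $0$ along a subsequence.

By Property \ref{static}, every regular character of $\mathcal C$ is therefore a profile, and all its extensions give $X$ the value prescribed by (\ref{wigner}). By the spectral theorem, $\mathcal H_{\rm reg}$ reduces all the $\mathcal O$'s, and
\begin{equation}\label{Op}
\mathcal O_\alpha(\phi,u)=\int\phi(\lda)e^{2\pi iuy}\,d\nu^p_\alpha\qquad\text{on }\mathcal H_{\rm reg}.
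\end{equation}
The map $p\mapsto\nu^p$ is continuous on regular characters, by compactness of the joint spectra. It is injective by Lemma \ref{unique}. By the Lusin--Souslin theorem, its image and its inverse are Borel. So on $\mathcal H_{\rm reg}$, every bounded Borel function of $p$ is a Borel function of countably many of the $\mathcal O$'s.

\smallskip\noindent\emph{Time evolution.} The string operators commute with $H$, while $Z(\lda)e^{-iLtH}=e^{-iLt\lda^2}e^{-iLtH}Z(\lda)$. Therefore, on $\mathcal H$,
\begin{equation}\label{evol}
\begin{aligned}
\mathcal U_t^{-1}\mathcal O_0(\phi,u)\,\mathcal U_t&=\mathcal O_0(\phi\,e^{2i\lda ut},u),\\
\mathcal U_t^{-1}\mathcal O_\alpha(\phi,u)\,\mathcal U_t&=\mathcal O_\alpha(\phi,u)\qquad(\alpha\in\II).
\end{aligned}
\end{equation}
In terms of measures, this is the map $\theta_t$ that transports $\nu_0$ by $y\mapsto y+\lda t/\pi$ and fixes the other $\nu_\alpha$.

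The subspace $\mathcal H_0=\bigcap_t\mathcal U_t^{-1}\mathcal H_{\rm reg}$ contains $\Psi$ and is invariant under the $\mathcal U_t$. By (\ref{evol}) it reduces all the $\mathcal O$'s, and hence all bounded Borel functions of $p$. By (\ref{Op}) and (\ref{evol}),
$$\mathcal U_t^{-1}F(\nu^p)\,\mathcal U_t=F(\theta_t\nu^p)\qquad\text{on }\mathcal H_0$$
for every bounded Borel function $F$.

Let $p$ be distributed according to the spectral measure of $\Psi$. Take for $F$ the indicator function of the image of $p\mapsto\nu^p$. We find that almost surely $\theta_t\nu^p=\nu^{p_t}$ for some profile $p_t$. This is (\ref{ghd}), and $p_t$ is unique by Lemma \ref{unique}. Now take $F$ such that $F(\nu^p)=f(p)$. We find that $\hf_t$ acts on $\mathcal H_0$ as the function $f(p_t)$. This proves (\ref{limit}) along the ultrafilter.

Since $\mathcal C$ is separable, $\omega_L$ converges on $\mathcal C$ along a subsequence. It converges along the whole sequence if the limits (\ref{limit}) exist at time $0$. The law of $p$ then does not depend on the ultrafilter, and (\ref{limit}) holds as an ordinary limit.
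\finprf

The profile is not random when $\omega_L$ is a product of states over cells of length $o(L)$, as for a gas prepared in local equilibrium cell by cell. To see this, cut the line at finitely many cell boundaries. By Lemma \ref{negl}(i) and (ii), the increment of $\hf$ between two cuts is, up to negligible terms, an operator localized between them and bounded by $C\Delta\hat m$. These operators are independent. So the limiting variance of $\hf$ is at most $C\,\mathbb E\sum(\Delta m)^2$, which tends to $0$ as the cuts become dense.

\section*{Conclusion}

We have shown that the repulsive NLSS model obeys nested GHD for any number of bosonic and fermionic components. The dynamics enters the proof through the conservation laws and through (\ref{evol}): the ZF generator evolves freely, and the string operators do not evolve at all. In this sense the super-Yangian symmetry of \cite{CR} governs the large-scale motion of the internal degrees of freedom.

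The theorem concerns the total density and the densities of all the quasi-particles. It does not describe the orientation of the local polarization in the internal space, and it does not assert that general local observables relax to a generalized Gibbs ensemble. It also takes the initial profile as given. Computing that profile for a Gibbs state is a question of equilibrium thermodynamics, which we have not addressed.

\appendix
\section{Appendix: auxiliary spaces}

We state the standard facts used in section \ref{sec3}. Take first $V=\CC^d$, purely even, with $d$ large. Formula (\ref{R}) can be written
$$R_{a,s}(u)=\frac{u+i(s-a)/2}{u+i(s+a)/2}\;\sigma\Big(1-\frac{i\Omega}{u+i(s-a)/2}\Big).$$
Up to the scalar factor, it defines the evaluation module $W_{a,s}(u)$ of $Y(gl(d))$.

\smallskip\noindent\emph{Fusion} \cite{KRS}. There is a rational intertwiner $\cR(u):W\otimes W'\to W'\otimes W$ satisfying (\ref{rtt}). It is regular and invertible off the imaginary axis and at infinity. The case $W'=V$ is the Yang--Baxter equation which shows that $T$ commutes with $\pi$.

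\smallskip\noindent\emph{Spectral decomposition} \cite{KRS,Mac}. The $gl(d)$-module $W_{a,s}\otimes W_{a,s}$ is multiplicity free. Its constituents have the diagrams
$$(s+\mu_1,\dots,s+\mu_a,s-\mu_a,\dots,s-\mu_1),$$
where $\mu$ is a partition contained in the $a\times s$ rectangle. On such a constituent, $\cR(u)$ acts as the scalar
$$\prod_{(j,l)\notin\mu}\frac{a+l-j-iu}{a+l-j+iu},\qquad1\le j\le a,\quad1\le l\le s .$$
The integer $a+l-j$ equals $1$ for the box $(a,1)$ and is at least $2$ for the other boxes. Let $E^c$ be the sum of the constituents with $\mu_a=0$, and $E^r$ the sum of the others. The signs of $J$, $\dot J$, $I$ and $\dot I$ can be read off from this formula.

\smallskip\noindent\emph{$T$-system.} The module $W_{a,s}(u-\frac i2)\otimes W_{a,s}(u+\frac i2)$ has exactly two composition factors,
$$W_{a,s-1}(u)\otimes W_{a,s+1}(u)\qquad\text{and}\qquad W_{a-1,s}(u)\otimes W_{a+1,s}(u).$$
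This is the $T$-system of type $A$ \cite{KNS}, together with the irreducibility criterion of \cite{Mol}. The kernel $E^c$ of the intertwiner $\cR(-i)$ is a proper non-zero submodule, and it does not contain the top constituent. It is therefore the second factor, and the quotient is the first. The scalar factors of the three products agree, which gives (\ref{Tsys}).

\smallskip\noindent\emph{The graded case.} By Schur--Weyl duality, all the projections and intertwiners above are given by elements of group algebras of symmetric groups. For large $d$ these algebras act faithfully, so the identities hold in the group algebras themselves. Only one site is involved at this stage, because the identities for $n$ sites follow by iteration. They remain true in the unitary representation by graded permutations on tensor powers of $\CC^{M|N}$. There, the module attached to a Young diagram is irreducible if the diagram fits in the $(M,N)$ hook, and zero otherwise \cite{BR}. In particular $E^r=0$ exactly when $(a,s+1)\notin\HH$, and $E^c=0$ exactly when $(a+1,s)\notin\HH$.

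\end{document}
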